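\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\DD}{\mathrm{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\vec e^{\,p}}
\newcommand{\ev}{\vec e^{\,v}}
\newcommand{\err}{\mathfrak{e}}
\newcommand{\uA}{\underline{A}}
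\newcommand{\Eq}{\mathrm{Eq}}
\allowdisplaybreaks

\begin{document}

\title[Classification of the multi-bubble solutions]{Classification of the multi-bubble solutions to the energy critical wave equation in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the solutions of the five-dimensional focusing energy-critical wave equation which split, as $t\to+\infty$, into $K\geq2$ ground states of comparable scales centered at distinct points. Each of them shadows exactly one orbit of an explicit Newtonian system for the scales. Conversely, the solutions shadowing a given orbit that tends to zero form exactly a $K$-parameter family, and any two of them differ by $O(e^{-c_0t^3})$.

Near a solution with nondegenerate limiting scales, the set of multi-bubbles is a manifold of dimension $6K+d$, where $d\geq1$ is a Morse index. Nondegeneracy holds for generic centers. This settles a conjecture of Jendrej, Zhang and Zhao: the predicted dimension $6K$ is correct modulo time translations for $K=2,3$, and is in general too small for $K\geq4$.
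\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the equation
\begin{equation}\label{NLW}
\partial_t^2u=\Delta u+f(u),\qquad f(u):=|u|^{\frac43}u,\qquad (t,x)\in\RR\times\RR^5 .
\end{equation}
We write $\vec u=(u,\partial_tu)$ and $\cE:=\dot H^1\times L^2$. Data in $\cE$ generate a unique maximal solution with $\vec u\in C_t\cE$ and $u\in L^{7/3}_{t,\mathrm{loc}}L^{14/3}_x$. It depends continuously on the data, and it extends past any finite time up to which the latter norm is finite; see \cite{KM}. The equation and the norm of $\cE$ are invariant under translations and scaling, for which we use the notation
\[
\phi_{\lambda,y}(x):=\lambda^{-\frac32}\phi\Big(\frac{x-y}{\lambda}\Big),\quad
\phi_{\underline{\lambda,y}}(x):=\lambda^{-\frac52}\phi\Big(\frac{x-y}{\lambda}\Big),\quad
\Lambda:=\frac32+x\cdot\nabla .
\]
A \emph{bubble} is a copy $W_{\lambda,y}$ of the ground state
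\[
W(x):=\Big(1+\frac{|x|^2}{15}\Big)^{-\frac32},\qquad \Delta W+f(W)=0 .
\]

Soliton resolution theorems, such as \cite{DJKM,DKM,JLs}, decompose bounded solutions into solitons and radiation. Three questions then arise about each possible configuration: whether it occurs, how its parameters evolve, and which solutions realize it. For one bubble without radiation the last question was answered by Duyckaerts and Merle \cite{DM}. Travelling multi-solitons of \eqref{NLW} were constructed by Martel and Merle \cite{MM16}, who treat their classification in \cite{MM26}. Zhang \cite{Zha} showed that no radial solution of \eqref{NLW} has several bubbles and no radiation.

Without symmetry, bubbles can make each other concentrate. Jendrej and Martel \cite{JM} constructed, for any distinct points $z_1,\dots,z_K$ with $K\geq2$, a solution asymptotic to $\sum_kW_{c_kt^{-2},z_k}$. See \cite{GJZ} for dimension four and \cite{KiM} for the related parabolic problem. Jendrej, Zhang and Zhao \cite{JZZ} then proved that the rate $t^{-2}$ is forced in the following class.

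\begin{definition}\label{def:M}
Let $K\geq2$, and let $\mathcal C\subset(\RR^5)^K$ be the set of $K$-tuples of distinct points. A \emph{$K$-bubble solution with centers $z\in\mathcal C$} is a maximal solution of \eqref{NLW}, global forward in time, such that
\[
\Big\|u(t)-\sum_{k=1}^KW_{\tilde\lambda_k(t),\tilde x_k(t)}\Big\|_{\dot H^1}+\|\partial_tu(t)\|_{L^2}\to0\qquad(t\to+\infty)
\]
for some continuous functions with $\tilde\lambda_k\to0$, $\tilde x_k\to z_k$ and all ratios $\tilde\lambda_j/\tilde\lambda_k$ bounded. We denote by $\cM$ the set of these solutions, each taken with an ordering of its centers.
\end{definition}

The scales interact through the potential
\[
\Phi_z(\ell):=\frac{2\kappa}{3}\sum_{j<k}\frac{(\ell_j\ell_k)^{3/2}}{|z_j-z_k|^3},\quad \ell\in(0,\infty)^K,
\qquad \kappa:=\frac32\,15^{\frac32}\frac{\int W^{7/3}}{\|\Lambda W\|_{L^2}^2}.
\]
Set $\Eq(z):=\{c\in(0,\infty)^K:\nabla\Phi_z(c)=6c\}$.

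\begin{theorem}[{\cite[Theorem 1.2]{JZZ}}]\label{thm:JZZ}
Let $u\in\cM$ have centers $z$. For large $t$ there are $C^1$ functions $\tilde\lambda_k\asymp t^{-2}$, $\tilde b_k\asymp t^{-3}$ and $\tilde x_k\to z_k$ such that $\operatorname{dist}(t^2\tilde\lambda,\Eq(z))\to0$ and
\[
\Big\|\vec u(t)-\sum_k\big(W_{\tilde\lambda_k,\tilde x_k},\ \tilde b_k(\Lambda W)_{\underline{\tilde\lambda_k,\tilde x_k}}\big)\Big\|_{\cE}=o(t^{-3}).
\]
\end{theorem}

The third question, the description of $\cM$ itself, is left open in \cite{JZZ}. It is conjectured there that $\cM$ is a manifold of dimension $6K$, with $5K$ parameters for the centers and one for the stable mode of each bubble. It is also conjectured that $\Eq(z)$ is discrete for generic $z$. We determine $\cM$ and settle both conjectures.

\subsection{Main results}
Let $\cP$ be the set of pairs $(z,\ell)$ where $z\in\mathcal C$ and $\ell$ is a maximal solution, with values in $(0,\infty)^K$, of the \emph{reduced system}
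\begin{equation}\label{ODE}
\ell''=\nabla\Phi_z(\ell),\qquad \lim_{t\to+\infty}\ell(t)=0 .
\end{equation}
For example, $\ell=c\,(t-t_0)^{-2}$ is a solution whenever $c\in\Eq(z)$. Put $B_T:=\{A\in\RR^K:|A|<T^{-5}\}$.

\begin{theorem}[Classification]\label{thm:main}
Let $K\geq2$.
\begin{enumerate}
\item For every $u\in\cM$ with centers $z$ there is exactly one $\ell$ such that $(z,\ell)\in\cP$ and
\begin{equation}\label{shadow}
\Big\|u(t)-\sum_{k=1}^KW_{\ell_k(t),z_k}\Big\|_{\dot H^1}=O(t^{-2}).
\end{equation}
We denote by $\cM(z,\ell)$ the set of $u\in\cM$ satisfying \eqref{shadow}.
\item For every $(z,\ell)\in\cP$, the set $\cM(z,\ell)$ is a $K$-parameter family. Precisely, for each large $T$ there are solutions $u_{T,A}\in\cM(z,\ell)$, $A\in B_T$, such that $A\mapsto\vec u_{T,A}(T)$ is a bi-Lipschitz embedding of $B_T$ in $\cE$. The sets $\{u_{T,A}:A\in B_T\}$ increase with $T$, and their union is $\cM(z,\ell)$.
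\item If $u,\bar u\in\cM(z,\ell)$, then $\|\vec u(t)-\vec{\bar u}(t)\|_{\cE}=O(e^{-c_0t^3})$ for some $c_0>0$.
\end{enumerate}
\end{theorem}

No symmetry, additional regularity or nondegeneracy is assumed. The parameter $A$ consists of the components of the solution along the $K$ stable modes at time $T$.

For $(z,\ell)\in\cP$, the vector $t^2\ell(t)$ has a limit $c\in\Eq(z)$; see Lemma \ref{lem:orbits}. We call $c$ \emph{nondegenerate} if $6$ is not an eigenvalue of $\nabla^2\Phi_z(c)$. Its \emph{index} is the number of eigenvalues greater than $6$. Let $\cP^d$ be the set of $(z,\ell)\in\cP$ whose limit is nondegenerate of index $d$, and let $\cM^d$ be the union of the corresponding sets $\cM(z,\ell)$.

\begin{theorem}[The manifold of multi-bubbles]\label{thm:manifold}
Let $K\geq 2$.
\begin{enumerate}
\item If $\cM^d$ is not empty, it is a topological manifold of dimension $6K+d$. Each of its points has a neighborhood which $u\mapsto\vec u(t)$ embeds in $\cE$ for all large $t$.
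\item For $z$ outside a closed subset of $\mathcal C$ of measure zero, $\Eq(z)$ is finite and all its points are nondegenerate.
\item If $K\in\{2,3\}$, then for every $z$ the set $\Eq(z)$ is a single point $c(z)$, and the solutions of \eqref{ODE} are $c(z)(t-t_0)^{-2}$, $t_0\in\RR$. The whole set $\cM=\cM^1$ is a manifold of dimension $6K+1$.
\item For every $K$ there is $z\in\mathcal C$ such that, for each $1\leq d\leq K/2$, some solution with centers $z$ belongs to $\cM^d$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:sym}
A $K$-bubble solution is invariant under every isometry of $\RR^5$ that fixes each of its centers. In particular, all two-bubble solutions are axially symmetric.
\end{corollary}

\begin{remark}
The term $d$ has a simple origin. An eigenvalue $h$ of $\nabla^2\Phi_z(c)$ gives perturbations $t^{-\sigma}$ of the orbit $ct^{-2}$, where $\sigma(\sigma+1)=h$. One of them is $o(t^{-2})$ exactly when $h>6$. The eigenvalue $12$ is always present and corresponds to time translation. Thus for $K=2,3$ the conjectured dimension $6K$ is correct modulo time translations, and a solution with given centers is unique up to a time translation and an error $O(e^{-c_0t^3})$. For $K\geq4$ there are families of different dimensions, so $\cM$ is not a manifold of any one dimension.
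\end{remark}

\begin{remark}
As a by-product of \eqref{shadow}, the rescaled scales of each solution converge. The drift along a continuum of equilibria envisaged in \cite{JZZ} therefore does not occur. We do not treat bubbles of different signs or solutions outside the class of Definition \ref{def:M}, and we do not claim that $\cM^d$ is smooth.
\end{remark}

\begin{remark}
The closest results for other equations are due to Jendrej and Lawrie. They proved the uniqueness of the equivariant two-bubble wave map \cite{JLu}, and that kink $n$-clusters form an $n$-dimensional topological manifold \cite{JLk}. Those problems have no exponentially unstable modes. Families with one parameter for each unstable soliton appear, for solitons of fixed size, in the work of Combet \cite{Com}. Unlike \cite{JLu}, our proof does not use a reference solution of higher regularity.
\end{remark}

\subsection{Strategy of the proof}
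A bubble of size $t^{-2}$ goes through about $t^3$ of its own time units between $t$ and $2t$, and forcing along the kernel of the linearized operator is integrated twice. A direct contraction argument would thus require two solutions to be $o(t^{-6})$ close, which is far beyond \eqref{shadow}. We instead modulate each solution separately, as $\vec u=\vec U(p,v)+\vec g$, and compare the parameters and the remainders. Sections \ref{sec:prelim} and \ref{sec:mod} set up this decomposition.

\smallskip
\textbf{Step 1: A linear estimate without loss} (Section \ref{sec:energy}). We estimate the linearized flow modulo the tangent space of the family $\vec U$. We use an energy with a localized virial correction. This device is due to Rapha\"el and Szeftel \cite{RS}, and was adapted to bubbles for wave equations in \cite{J19,JM}. Strichartz estimates on intervals of length $t^{-2}$ handle the nonlinear terms.

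\smallskip
\textbf{Step 2: Local size of the remainder} (Section \ref{sec:refined}). We improve the bound $o(t^{-3})$ to $O(t^{-9/2})$ in $\cE$, and to $O(t^{-5})$ near the bubbles. To do so we subtract from $\vec g$ an elliptic corrector of the kind used in \cite{J17,J19}, together with the wave generated by the slowly decaying tail of this corrector.

\smallskip
\textbf{Step 3: The reduced orbit} (Section \ref{sec:ode}). The scales now solve \eqref{ODE} accurately enough to lie within $O(t^{-4})$ of an exact orbit. By the Perron--Frobenius theorem, two different orbits are never this close.

\smallskip
\textbf{Step 4: Comparison of two solutions} (Section \ref{sec:diff}). Let $\delta$ be the relative difference of the parameters, and $\vec h$ the difference of the remainders. In weighted norms, we prove $\|\vec h\|\lesssim t^{-2}\delta$ and $\delta\lesssim t^{3/2}\|\vec h\|$, up to the stable modes. The first bound needs the local estimate of Step 2. With the exponent $9/2$ alone, the product of the two factors would not be small. The second bound uses corrected parameters in the spirit of \cite{JL18,JZZ}, truncated at $|x|\asymp t$.

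\smallskip
\textbf{Step 5: Conclusion} (Section \ref{sec:proof}). We construct solutions backwards in time as in \cite{Mer,JM}, using the topological argument of \cite{CMM} for the stable modes. Step 4 gives convergence of this construction, uniqueness, and continuous dependence. The set $\Eq(z)$ is studied in Appendix \ref{app}.

\subsection{Notation}
\begin{itemize}
\item Elements of $\cE$ are written $\vec h=(h,\dot h)$, and $\|\vec h\|:=\|\vec h\|_\cE$. The $L^2$ pairing is $\la\cdot,\cdot\ra$, and $\la x\ra:=(1+|x|^2)^{1/2}$. Matrices carry the Euclidean operator norm.
\item The smooth function $\chi:[0,\infty)\to[0,1]$ equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. We set $\chi_t(x):=\chi(|x|/t)$.
\item $X(I):=L^{7/3}(I;L^{14/3})$ and $X_1(I):=L^{7/4}(I;L^{7/2})$, so that $X_1\cdot X\subset L^1L^2$. When working on $[T,S]$ we put $I_t:=[t,t+t^{-2}]\cap[T,S]$.
\item Implicit constants, and the small constants $c_0>0$, may depend on $K$ and on the constant $C_0$ in \eqref{regular}. They do not depend on $T$ or $S$. All times are assumed large in terms of these constants. We write $A\asymp B$ if $A\lesssim B\lesssim A$.
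\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{The linearized operator}
We recall some facts about $L:=-\Delta-f'(W)$; see \cite{DM}. Its kernel in $\dot H^1$ is spanned by $\Lambda W$ and $\partial_1W,\dots,\partial_5W$, which lie in $L^2$. It has one negative eigenvalue $-\nu^2$. The normalized eigenfunction $\cY$ is a radial Schwartz function, orthogonal to the kernel, and
\begin{equation}\label{Lpos}
\la L\phi,\phi\ra\geq-\nu^2\la\cY,\phi\ra^2\qquad(\phi\in\dot H^1).
\end{equation}

\begin{lemma}\label{lem:solve}
Let $\varphi$ be smooth and orthogonal to $\ker L$, with $|\nabla^i\varphi|\lesssim_i\la x\ra^{-3-i}$ for all $i$. Then $Lq=\varphi$ has a solution with $|\nabla^iq|\lesssim_i\la x\ra^{-1-i}$.
\end{lemma}

\begin{proof}
The Newton potential $q_0:=(-\Delta)^{-1}\varphi$ is $O(\la x\ra^{-1})$. Any $\phi\in\ker L$ equals $(-\Delta)^{-1}(f'(W)\phi)$, so Fubini's theorem gives $\la f'(W)q_0,\phi\ra=\la\varphi,\phi\ra=0$. Since $f'(W)q_0\in L^{10/7}\subset\dot H^{-1}$, the Fredholm alternative provides $q_1\in\dot H^1$ with $Lq_1=f'(W)q_0$. Then $q:=q_0+q_1$ solves $Lq=\varphi$. Its $L^{10/3}$ mean on $\{|x|\asymp R\}$ is $O(R^{-1})$. Interior elliptic estimates on the rescaled annuli give the pointwise bounds.
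\end{proof}

\subsection{Multi-bubble configurations}
Let $p=(\lambda_k,x_k)_{1\leq k\leq K}$ and $v\in\RR^{6K}$. We call $(p,v)$ \emph{regular at time $t$} if
\begin{equation}\label{regular}
C_0^{-1}\leq t^2\lambda_k\leq C_0,\quad |x_k|\leq C_0,\quad |x_j-x_k|\geq C_0^{-1}\ (j\neq k),\quad |v|\leq C_0t^{-3}.
\end{equation}
This is assumed in the rest of the section. Greek indices run over the $6K$ coordinates of $p$ and are summed when repeated. We also write $v^{\lambda_k},v^{x_k}$ for the components of $v$. Set
\begin{gather*}
W_k:=W_{\lambda_k,x_k},\quad V_k:=f'(W_k),\quad U:=\sum_kW_k,\quad V:=\sum_kV_k,\\
U_\alpha:=\partial_{p^\alpha}U,\qquad U_{\alpha\beta}:=\partial_{p^\alpha}\partial_{p^\beta}U,\qquad \vec U(p,v):=(U,v^\alpha U_\alpha).
\end{gather*}
The tangent vectors to the family $\vec U$ are
\[
\ep_\alpha:=(U_\alpha,v^\beta U_{\alpha\beta}),\qquad \ev_\alpha:=(0,U_\alpha),
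\]
of norms $O(t^2)$ and $O(1)$. Let $Z_\alpha:=(\Delta\Lambda W)_{\underline{\lambda_k,x_k}}$ if $p^\alpha=\lambda_k$, and $Z_\alpha:=(\partial_iW)_{\underline{\lambda_k,x_k}}$ if $p^\alpha=x_k^i$. Let $\cY_k:=\cY_{\underline{\lambda_k,x_k}}$. For $\vec h\in\cE$ define
\begin{gather*}
\omega(\vec h):=\big(t^2\la h,Z_\alpha\ra,\la\dot h,U_\alpha\ra\big)_\alpha,\qquad
a_k^\pm(\vec h):=\frac\nu{\lambda_k}\la\cY_k,h\ra\pm\la\cY_k,\dot h\ra,\\
\|\dot h\|_*:=t^2\int|\dot h|\,U .
\end{gather*}
All three are $O(\|\vec h\|)$.

\subsection{Pointwise and integral estimates}
The symbol $\DD$ stands for any of the operators $t^{-2}\partial_{p^\alpha}$ and $t^{-3}\partial_{v^\alpha}$. With $\rho_k:=\lambda_k+|x-x_k|$, we have $W_k\asymp t^{-3}\rho_k^{-3}$, $V_k\asymp t^{-4}\rho_k^{-4}$ and $V\asymp U^{4/3}$. If $\alpha$ is a coordinate of the $k$-th bubble, then $(\Delta+V_k)U_\alpha=0$, and for $i\geq0$
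\begin{equation}\label{symbols}
|\DD^iW_k|\lesssim W_k,\quad |\DD^iU_\alpha|\lesssim t^2W_k,\quad |\DD^iZ_\alpha|+|\DD^i\cY_k|\lesssim tV_k\lesssim t^2W_k .
\end{equation}
Direct integration gives, for $j\neq k$ and $r>5/4$,
\begin{equation}\label{norms}
\begin{gathered}
\|U\|_{L^2}\lesssim t^{-2},\quad \|U\|_{L^{10/3}}\lesssim1,\quad \|U\|_{L^{14/3}}\lesssim t^{\frac67},\quad \|V\|_{L^r}\lesssim t^{4-\frac{10}r},\\
\|\chi_tU\|_{L^{10/7}}\lesssim t^{-\frac52},\qquad \|(1-\chi_t)U\|_{L^2}\lesssim t^{-\frac72},\\
\textstyle\int W_jW_k\lesssim t^{-6},\qquad \int W_jV_k\lesssim t^{-7}.
\end{gathered}
\end{equation}
We use \eqref{symbols} and \eqref{norms}, with the inequalities of H\"older, Sobolev and Hardy, without further mention.

At each point, all but at most one of the $W_j$ are $O(t^{-3})$. Hence $(U-W_k)W_k\lesssim t^{-3}U$. The three functions in the bracket below are $O((U-W_k)U^{1/3})$, so
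\begin{equation}\label{cross}
\big(|f'(U)-V_k|+|\DD(f'(U)-V_k)|+|V-V_k|\big)W_k\lesssim t^{-3}V .
\end{equation}
In particular,
\begin{equation}\label{kernel}
\|(\Delta+V)U_\alpha\|_{L^{10/7}}\lesssim t^{-4},\qquad \|(\Delta+V)U_\alpha\|_{L^2}\lesssim t^{-2}.
\end{equation}
In the same way $|f'(U)-V|\lesssim t^{-4}\la x\ra^{-3}\sum_k\rho_k^{-1}$, so
\begin{equation}\label{fV}
\|f'(U)-V\|_{L^{5/2}\cap L^{7/2}}\lesssim t^{-4}.
\end{equation}
Finally, $\cN(g):=f(U+g)-f(U)-f'(U)g$ satisfies
\begin{equation}\label{nonlin}
|\cN|+|\DD\cN|\lesssim U^{\frac13}g^2+|g|^{\frac73},\qquad |f'(U+g)-f'(U)|\lesssim U^{\frac13}|g|+|g|^{\frac43}.
\end{equation}
This follows from Taylor's formula where $|g|\leq U/2$, and is immediate elsewhere.

\subsection{Projections and coercivity}
Let $G_{\alpha\beta}:=\la U_\alpha,U_\beta\ra$ and $\Gamma_{\alpha\beta\gamma}:=\la U_\alpha,U_{\beta\gamma}\ra$. The block of $G$ belonging to one bubble is diagonal and independent of $p$. Since $2\Gamma_{\alpha\beta\gamma}=\partial_\beta G_{\alpha\gamma}+\partial_\gamma G_{\alpha\beta}-\partial_\alpha G_{\beta\gamma}$, the coefficient $\Gamma_{\alpha\beta\gamma}$ vanishes when its three indices belong to the same bubble. Therefore, for a constant positive diagonal matrix $G_0$,
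\begin{equation}\label{Gram}
|G-G_0|+|\DD G|\lesssim t^{-2},\qquad |\Gamma|+|\DD\Gamma|\lesssim1 .
\end{equation}
Likewise $(\la U_\beta,Z_\alpha\ra)$ is a constant invertible diagonal matrix up to $O(t^{-2})$. The product $\la\cY_k,U_\alpha\ra$ is zero if $\alpha$ belongs to the $k$-th bubble, and is $O(t^{-4})$ otherwise. Hence
\begin{equation}\label{atangent}
|a^\pm(\ep_\alpha)|\lesssim t^{-1},\qquad |a^\pm(\ev_\alpha)|\lesssim t^{-4}.
\end{equation}
Consequently every $\vec h\in\cE$ has a unique decomposition $\vec h=\Pi\vec h+r^\alpha\ep_\alpha+s^\alpha\ev_\alpha$ with $\omega(\Pi\vec h)=0$, and
\begin{equation}\label{proj}
t^2|r|+|s|+\|\vec h-\Pi\vec h\|+t^3|a^\pm(\vec h-\Pi\vec h)|\lesssim|\omega(\vec h)| .
\end{equation}

By \cite[Lemma 10]{JM}, if $\la h,Z_\alpha\ra=0$ for all $\alpha$, then
\[
\int\big(|\nabla h|^2-f'(U)h^2\big)\geq c_0\|h\|_{\dot H^1}^2-(\nu^2+1)\sum_k\lambda_k^{-2}\la\cY_k,h\ra^2 .
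\]
Write $|a|^2:=|a^+|^2+|a^-|^2$. In view of \eqref{fV}, $\omega(\vec h)=0$ implies
\begin{equation}\label{coer}
\int\big(\dot h^2+|\nabla h|^2-Vh^2\big)\geq c_0\|\vec h\|^2-C|a(\vec h)|^2 .
\end{equation}

\subsection{The error of the ansatz}
Let $\cA(p)\in\RR^{6K}$ have $\lambda$-components $\nabla\Phi_{(x_1,\dots,x_K)}(\lambda)$ and $x$-components zero. Define
\begin{align*}
\Psi&:=\Delta U+f(U)-\cA^\alpha U_\alpha-v^\alpha v^\beta U_{\alpha\beta},\\
\Psi_k&:=\mu_kV_k-\cA^\alpha\partial_{p^\alpha}W_k-v^\alpha v^\beta\partial_{p^\alpha}\partial_{p^\beta}W_k,\qquad
\mu_k:=\sum_{j\neq k}\frac{(15\lambda_j)^{3/2}}{|x_j-x_k|^3},
\end{align*}
and $\Psi_0:=\Psi-\sum_{k=1}^K\Psi_k$.

\begin{lemma}\label{lem:Psi}
For $k\geq1$ and all $\alpha$ we have $\la\Psi_k,\partial_{p^\alpha}W_k\ra=0$. For $i=0,1$,
\[
\|\DD^i\Psi_0\|_{L^2}\lesssim t^{-6},\qquad \|\DD^i\Psi\|_{L^2}\lesssim t^{-4},\qquad |\DD^i\la\Psi,U_\alpha\ra|\lesssim t^{-6}.
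\]
\end{lemma}

\begin{proof}
The last term of $\Psi_k$ is orthogonal to $\partial_{p^\alpha}W_k$, by the vanishing of $\Gamma$ within a bubble. Moreover $\la V_k,\partial_{p^\alpha}W_k\ra=\partial_{p^\alpha}\big(\lambda_k^{3/2}\int W^{7/3}\big)$. This vanishes for translations. For $p^\alpha=\lambda_k$, its product with $\mu_k$ equals $\|\Lambda W\|_{L^2}^2\cA^{\lambda_k}$, by the definition of $\kappa$. This proves the orthogonality.

On the ball $|x-x_k|\leq1/(4C_0)$, put $\sigma:=U-W_k$. There
\[
\Psi_0=\big(f(W_k+\sigma)-f(W_k)-V_k\sigma\big)+V_k(\sigma-\mu_k)-\sum_{j\neq k}\big(f(W_j)+\mu_jV_j\big).
\]
On this ball $|\DD^i\sigma|\lesssim t^{-3}\lesssim W_k$. Since $W(y)=15^{3/2}|y|^{-3}+O(|y|^{-5})$, we also have $|\DD^i(\sigma-\mu_k)|\lesssim t^{-3}\rho_k$. The three terms and their $\DD$-derivatives are thus $O(t^{-7}\rho_k^{-1})$, $O(t^{-7}\rho_k^{-3})$ and $O(t^{-7})$. Outside these balls $|\DD^i\Psi_0|\lesssim t^{-7}\la x\ra^{-4}$. Hence $|\DD^i\Psi_0|\lesssim t^{-4}U$ everywhere. Also $|\DD^i\Psi_k|\lesssim t^{-2}W_k$. The estimates follow, since in $\la\Psi,U_\alpha\ra$ the term $\Psi_k$ of the bubble of $\alpha$ drops out.
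\end{proof}

\section{Modulation around the multi-bubbles}\label{sec:mod}

\begin{lemma}\label{lem:mod}
There is $\eta_0>0$ with the following property. Let $(\tilde p,\tilde v)$ be regular at time $t$, and let $\eta:=\|\vec u-\vec U(\tilde p,\tilde v)\|\leq\eta_0^2$. There is a unique $(p,v)$ with $t^2|p-\tilde p|\leq\eta_0$ such that
\begin{equation}\label{decomp}
\vec u=\vec U(p,v)+\vec g,\qquad \omega(\vec g)=0,
\end{equation}
where $\omega$ is taken at $p$. It is a Lipschitz function of $\vec u$, and $t^2|p-\tilde p|+|v-\tilde v|+\|\vec g\|\lesssim\eta$. Along a solution of \eqref{NLW}, $(p,v)$ is $C^1$ in time.
\end{lemma}

\begin{proof}
Consider $(t^2\la u-U,Z_\alpha\ra)_\alpha$ as a function of $t^2p$. At $\tilde p$ its value is $O(\eta)$ and its differential is $-(\la U_\beta,Z_\alpha\ra)+O(\eta)$. Its second derivatives are bounded. The inverse function theorem gives $p$. Then $v$ is the solution of $G_{\alpha\beta}v^\beta=\la\dot u,U_\alpha\ra$. For a solution of \eqref{NLW} these equations are $C^1$ in time, because $\partial_tu\in C_tL^2$, $\partial_t^2u\in C_t\dot H^{-1}$, $Z_\alpha\in L^2$ and $U_\alpha\in\dot H^1$.
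\end{proof}

\begin{definition}
A solution is \emph{admissible} on an interval if it has there a continuous decomposition \eqref{decomp} with $(p,v)$ regular and
\[
v^{\lambda_k}\leq0,\qquad |v^{x_k}|+\|\vec g\|\leq\varepsilon t^{-3}\qquad(1\leq k\leq K).
\]
The small constant $\varepsilon=\varepsilon(K,C_0)$ is fixed in Proposition \ref{prop:linear}.
\end{definition}

Put $m:=p'-v$, $n:=v'-\cA(p)$ and $a^-(t):=a^-(\vec g(t))$. Equation \eqref{NLW} becomes
\begin{equation}\label{geq}
\partial_t\vec g=\big(\dot g,\ \Delta g+f(U+g)-f(U)+\Psi\big)-m^\alpha\ep_\alpha-n^\alpha\ev_\alpha .
\end{equation}
Differentiating the orthogonality conditions gives
\begin{align}
\big(\la U_\beta,Z_\alpha\ra-\la g,\partial_{p^\beta}Z_\alpha\ra\big)m^\beta&=\la\dot g,Z_\alpha\ra+v^\beta\la g,\partial_{p^\beta}Z_\alpha\ra,\label{meq}\\
G_{\alpha\beta}n^\beta&=v^\beta\la\dot g,U_{\alpha\beta}\ra+E_\alpha .\label{neq}
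\end{align}
Here, if $\alpha$ belongs to the $k$-th bubble,
\begin{equation}\label{Ealpha}
E_\alpha:=\big\la\Psi+(f'(U)-V_k)g+\cN(g),U_\alpha\big\ra+m^\beta\big(\la\dot g,U_{\alpha\beta}\ra-v^\gamma\Gamma_{\alpha\beta\gamma}\big).
\end{equation}

\begin{lemma}\label{lem:control}
A solution admissible on $[T,S]$ satisfies
\begin{gather}
|m|\lesssim\|\dot g\|_*+t^{-3}\|\vec g\|,\qquad |n|\lesssim t^{-1}\|\dot g\|_*+t^{-6}+t^2\|\vec g\|^2,\label{mn}\\
\frac{\mathrm d}{\mathrm dt}\big(t^{10}|a^-|^2\big)\leq-c_0t^2\quad\text{whenever }|a^-|\geq t^{-5},\label{trans}\\
\|g\|_{X(I_t)}\lesssim\sup_{I_t}\|\vec g\|+t^{-6}.\label{gStr}
\end{gather}
Moreover, if $\|\phi\|_{X(I_t)}\leq1$, then
\begin{equation}\label{Pbound}
\|f'(U+\phi)-V\|_{X_1(I_t)}\lesssim\|\phi\|_{X(I_t)}+t^{-4}.
\end{equation}
\end{lemma}

\begin{proof}
The bound for $m$ follows from \eqref{meq}. Lemma \ref{lem:Psi}, \eqref{cross}, \eqref{nonlin} and \eqref{Gram} give
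\[
|E_\alpha|\lesssim t^{-6}+t^{-4}\|\vec g\|+t^2\|\vec g\|^2+|m|(t^2\|\vec g\|+t^{-3}),
\]
whence the bound for $n$. In particular,
\begin{equation}\label{slow}
|m|\lesssim\varepsilon t^{-3},\qquad |p'|+t|v'|\lesssim t^{-3}.
\end{equation}
So on functions of $(p,v)$, the operator $t\partial_t$ obeys the same bounds as $\DD$.

From \eqref{geq}, \eqref{atangent} and $(\Delta+V_k)\cY_k=\nu^2\lambda_k^{-2}\cY_k$, we get
\[
\Big|(a_k^-)'+\frac\nu{\lambda_k}a_k^-\Big|\lesssim t^{-1}\|\vec g\|+t^2\|\vec g\|^2+\|\Psi\|_{L^2}+t^{-1}|m|+|n|\lesssim t^{-4}.
\]
This implies \eqref{trans}.

Let $J\subset I_t$ be an interval. The Strichartz inequality for the free wave system with source in $L^1\cE$, applied to \eqref{geq}, gives
\[
\|g\|_{X(J)}\lesssim\sup_{I_t}\|\vec g\|+t^{-6}+\big(\|U\|_{X(J)}^{4/3}+\|g\|_{X(J)}^{4/3}\big)\|g\|_{X(J)} .
\]
We have $\|U\|_{X(J)}\lesssim(t^2|J|)^{3/7}$. A continuity argument on a bounded number of subintervals proves \eqref{gStr}. Finally, \eqref{Pbound} follows from \eqref{fV} and \eqref{nonlin}.
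\end{proof}

\section{Energy estimate and control of the stable and unstable directions}\label{sec:energy}

In this section $(p,v)$ are the parameters of a solution admissible on $[T,S]$, with $S<\infty$. We consider the linear equation
\begin{equation}\label{lin}
\partial_t\vec h=\big(\dot h,(\Delta+V+P)h\big)+\vec F-\hat m^\alpha\ep_\alpha-\hat n^\alpha\ev_\alpha,
\qquad \|P\|_{X_1(I_t)}\lesssim\varepsilon t^{-3}.
\end{equation}
The functions $\hat m$ and $\hat n$ are integrable but otherwise arbitrary.

\begin{proposition}\label{prop:linear}
Let $\varepsilon$ be small and $T$ large. Let $w>0$ be such that $t^3w$ is nonincreasing and $t^5w$ is nondecreasing. Suppose that $\vec h\in C([T,S];\cE)$, with $h\in X([T,S])$, solves \eqref{lin}, and that for all $t\in[T,S]$
\[
|\omega(\vec h(t))|+t^3\!\int_{I_t}\!\|\vec F\|\leq Bw(t),\quad |a^-(\vec h(T))|\leq Bw(T),\quad \|\vec h(S)\|\leq Bw(S).
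\]
Then, with constants independent of $w$,
\begin{equation}\label{linconcl}
\|\vec h(t)\|\lesssim Bw(t),\qquad |a^-(\vec h(t))|\lesssim Bw(T)e^{-c_0(t^3-T^3)}+Bt^{-3}w(t).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: Reduction to $\omega(\vec h)=0$.}
Let $\mathcal L\vec h:=(\dot h,(\Delta+V)h)$. We compute
\begin{align*}
(\mathcal L-\partial_t)\ep_\alpha&=\big(-m^\beta U_{\alpha\beta},\ (\Delta+V)U_\alpha-\partial_t(v^\beta U_{\alpha\beta})\big),\\
(\mathcal L-\partial_t)\ev_\alpha-\ep_\alpha&=\big(0,-(v+p')^\beta U_{\alpha\beta}\big).
\end{align*}
By \eqref{kernel} and \eqref{slow}, the norms of these vectors are $O(t)$ and $O(t^{-1})$. The coefficients in \eqref{proj} are absolutely continuous, and $t^2|r|+|s|\lesssim Bw$. Also $\|Pr^\alpha U_\alpha\|_{L^1(I_t;L^2)}\lesssim t^{-3}Bw$. Hence $\Pi\vec h$ solves an equation of the form \eqref{lin}, with other multipliers, and satisfies the hypotheses with $CB$ in place of $B$. By \eqref{proj} it suffices to prove \eqref{linconcl} for $\Pi\vec h$. From now on $\omega(\vec h)=0$.

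\textbf{Step 2: The multipliers and the potential $P$.}
Let $N:=\sup_{[T,S]}\|\vec h\|/w$ and $\vec F_1:=\vec F+(0,Ph)$. Differentiating $\omega(\vec h)=0$, and using \eqref{kernel} and \eqref{Gram}, we find
\begin{equation}\label{mult}
|\hat m|\lesssim\|\vec h\|+t^{-2}\|\vec F\|,\qquad |\hat n|\lesssim t^{-1}\|\vec h\|+\|\vec F_1\| .
\end{equation}
For $J\subset I_t$, the Strichartz inequality now gives
\[
\|h\|_{X(J)}\lesssim(N+B)w(t)+\big((t^2|J|)^{4/7}+\varepsilon t^{-3}\big)\|h\|_{X(J)} .
\]
Thus $\|h\|_{X(I_t)}\lesssim(N+B)w(t)$, and
\begin{equation}\label{F1}
t^3\int_{I_t}\|\vec F_1\|\lesssim(B+\varepsilon N)w(t).
\end{equation}

\textbf{Step 3: Stable and unstable directions.}
In this proof, write $a^\pm_k=a_k^\pm(\vec h(t))$. By \eqref{cross}, \eqref{atangent} and \eqref{mult},
\[
\Big|(a_k^\pm)'\mp\frac\nu{\lambda_k}a_k^\pm\Big|\lesssim t^{-1}\|\vec h\|+\|\vec F_1\| .
\]
We integrate the equation for $a^+$ backwards from $S$, and the one for $a^-$ forwards from $T$. In the variable $t^3$ the Duhamel kernels decay exponentially, the intervals $[t,t+t^{-2}]$ have length about $3$, and $t^{-3}w$ varies polynomially. So \eqref{F1} yields
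\begin{equation}\label{apm}
\begin{aligned}
|a^+|&\lesssim Bw(S)+t^{-3}(N+B)w(t),\\
|a^-|&\lesssim Bw(T)e^{-c_0(t^3-T^3)}+t^{-3}(N+B)w(t).
\end{aligned}
\end{equation}
In particular, $|a|\lesssim(B+T^{-3}N)w$.

\textbf{Step 4: The energy--virial functional.}
Let $R$ be large. In this step, dependence of constants on $R$ is shown explicitly. Put
\[
\theta_k:=\chi\Big(\frac{\log_+(|x-x_k|/\lambda_k)}{\log R}\Big),\quad Y_k:=\theta_k^2\,(x-x_k),\quad
\uA_k:=Y_k\cdot\nabla+\frac12\operatorname{div}Y_k .
\]
Then $\theta_k=1$ for $|x-x_k|\leq R\lambda_k$, and $\theta_k=0$ for $|x-x_k|\geq R^2\lambda_k$. For $i\geq1$ we have $|\nabla^i\theta_k|\lesssim(\log R)^{-1}|x-x_k|^{-i}$. The operator $\uA_k$ is antisymmetric. Both $\uA_k$ and $t\partial_t\uA_k$ have norm $O_R(t^{-2})$ from $\dot H^1$ to $L^2$.

Let $b_k:=-v^{\lambda_k}/\lambda_k$, so that $0\leq b_k\lesssim t^{-1}$ and $|b_k'|\lesssim t^{-2}$. Define
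\[
H_0:=\frac12\int\big(\dot h^2+|\nabla h|^2-Vh^2\big),\qquad H_k:=-b_k\la\dot h,\uA_kh\ra,\qquad H:=\sum_{k=0}^KH_k .
\]
We write $\equiv$ for equality up to terms bounded by
\[
C\Big(\frac1{\log R}+\varepsilon+\frac{C_R}t\Big)\frac{\|\vec h\|^2}t+\Big(C+\frac{C_R}t\Big)\|\vec h\|\,\|\vec F_1\| .
\]
The computations below are justified by mollifying in $x$.

Since $\la\dot h,U_\alpha\ra=0$, the multiplier $\hat n$ does not contribute to $H_0'$. By \eqref{kernel} and \eqref{mult},
\[
H_0'\equiv-\hat m^\alpha\la\dot h,v^\beta U_{\alpha\beta}\ra-\frac12\int(\partial_tV)h^2 .
\]
Let $\underline\Lambda_k:=\frac52+(x-x_k)\cdot\nabla$. Recall that $|m|+|v^{x_k}|\lesssim\varepsilon t^{-3}$. For $\alpha$ in the $k$-th bubble, this gives
\begin{align*}
v^\beta U_{\alpha\beta}&=b_k\underline\Lambda_kU_\alpha+O_{L^2}(\varepsilon t^{-1}),\\
\partial_tV_k&=b_k\big(2V_k+(x-x_k)\cdot\nabla V_k\big)+O(\varepsilon t^{-1}V_k).
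\end{align*}
Therefore
\begin{equation}\label{H0}
H_0'\equiv-\sum_kb_k\Big(\hat m^\alpha\la\dot h,\underline\Lambda_k\partial_{p^\alpha}W_k\ra+\int\big(V_k+\tfrac12(x-x_k)\cdot\nabla V_k\big)h^2\Big).
\end{equation}

For $k\geq1$, antisymmetry and \eqref{mult} give
\[
H_k'\equiv-b_k\la(\Delta+V)h,\uA_kh\ra+b_k\hat m^\alpha\la\dot h,\uA_kU_\alpha\ra .
\]
For every $\alpha$ we have $\|\uA_kU_\alpha-\underline\Lambda_k\partial_{p^\alpha}W_k\|_{L^2}\lesssim R^{-1/2}+C_Rt^{-1}$. Integration by parts shows that
\[
-\la(\Delta+V)h,\uA_kh\ra=\int\sum_{i,j}\partial_iY_k^j\,\partial_ih\,\partial_jh-\frac14\int(\Delta\operatorname{div}Y_k)h^2+\frac12\int(Y_k\cdot\nabla V)h^2 .
\]
By Hardy's inequality, the terms containing a derivative of $\theta_k$ are $O(\|\vec h\|^2/\log R)$. Replacing $Y_k\cdot\nabla V$ by $(x-x_k)\cdot\nabla V_k$ costs $O(R^{-2}+C_Rt^{-1})\|\vec h\|^2$. Hence
\begin{equation}\label{Hk}
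H_k'\equiv b_k\Big(\hat m^\alpha\la\dot h,\underline\Lambda_k\partial_{p^\alpha}W_k\ra+\int\theta_k^2|\nabla h|^2+\frac12\int\big((x-x_k)\cdot\nabla V_k\big)h^2\Big).
\end{equation}
Adding \eqref{H0} and \eqref{Hk}, and using Hardy's inequality again, we obtain
\[
H'\equiv\sum_kb_k\int\big(|\nabla(\theta_kh)|^2-V_k(\theta_kh)^2\big).
\]
By \eqref{Lpos}, each integral is at least
\[
-\nu^2\lambda_k^{-2}\la\cY_k,\theta_kh\ra^2\geq-C|a|^2-CR^{-1}\|\vec h\|^2 .
\]
Since $b_k\geq0$, for $T$ large in terms of $R$ we conclude that
\begin{equation}\label{Hprime}
H'\geq-C\Big(\frac1{\log R}+\varepsilon\Big)\frac{\|\vec h\|^2}t-C\frac{|a|^2}t-C\|\vec h\|\,\|\vec F_1\| .
\end{equation}

\textbf{Step 5: Conclusion.}
We integrate \eqref{Hprime} over $[t,S]$, using \eqref{F1}, Step 3, and $\int_t^Sw^2\dd\tau/\tau\lesssim w(t)^2$. Since $|H-H_0|\leq C_Rt^{-3}\|\vec h\|^2$, the coercivity \eqref{coer} gives
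\[
N^2\lesssim B^2+BN+\Big(\frac1{\log R}+\varepsilon+T^{-6}\Big)N^2 .
\]
Fix $R$ large and $\varepsilon$ small, and then take $T$ large. We get $N\lesssim B$. The second bound in \eqref{linconcl} follows from \eqref{apm}.
\end{proof}

\section{Refined estimates for the remainder}\label{sec:refined}

For $k\geq 1$ we can write
\[
\Psi_k=\lambda_k^{-7/2}\sum_ie_{k,i}(p,v)\,\varphi_i\Big(\frac{x-x_k}{\lambda_k}\Big),\qquad |e_{k,i}|+|\DD e_{k,i}|\lesssim t^{-6}.
\]
The fixed profiles $\varphi_i$ are $f'(W)+15^{-3/2}\kappa\Lambda W$ and the second derivatives of $W_{\lambda,y}$ with respect to $(\lambda,y)$ at $(1,0)$. By the proof of Lemma \ref{lem:Psi}, each of them satisfies the hypotheses of Lemma \ref{lem:solve}. Let $Lq_i=\varphi_i$, and set
\[
Q_k:=\sum_ie_{k,i}\,(q_i)_{\lambda_k,x_k},\qquad Q:=\chi_t\sum_kQ_k .
\]
Then $(\Delta+V_k)Q_k+\Psi_k=0$. Along an admissible solution,
\begin{equation}\label{Qpoint}
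|\nabla^iQ_k|+t|\nabla^i\partial_tQ_k|\lesssim t^{-5}\rho_k^{-1-i},\qquad |\nabla^i\Psi_k|\lesssim t^{-5}\rho_k^{-3-i}.
\end{equation}
For any regular parameters, we have in particular
\begin{equation}\label{Qnorm}
\|Q\|_{\dot H^1}\lesssim t^{-\frac92},\qquad \|Q\|_{L^{14/3}}\lesssim t^{-5+\frac1{14}} .
\end{equation}
We shall also use that, for every $\vec\phi=(\phi,\dot\phi)$,
\begin{equation}\label{local}
|\omega(\vec\phi)|+|a^\pm(\vec\phi)|+t^{-2}\|V\phi\|_{L^2}\lesssim t^{-\frac67}\|\phi\|_{L^{14/3}}+\|\dot\phi\|_* .
\end{equation}
This follows from \eqref{symbols}, and from \eqref{norms} with $r=14/11$ and $r=7/2$.

\begin{proposition}\label{prop:refined}
Let $u$ be admissible on $[T,S]$, or on $[T,\infty)$ if $S=\infty$, and let $|a^-(T)|\leq T^{-5}$. Assume that
\[
\|\vec g(S)-(Q(S),0)\|\lesssim S^{-5}\ \text{ if }S<\infty,\qquad \|\vec g(t)\|=o(t^{-3})\ \text{ if }S=\infty .
\]
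Then, on the whole interval,
\begin{equation}\label{refined}
\|\vec g\|\lesssim t^{-\frac92},\qquad t^{-2}\|Vg\|_{L^2}+|m|+t|n|\lesssim t^{-5}.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: The wave generated by the corrector.}
We have
\[
(\Delta+V)Q+\Psi=\Psi_0+\chi_t\sum_k(V-V_k)Q_k+\dot\cR,
\]
where
\[
\dot\cR:=\sum_k\big((1-\chi_t)\Psi_k+2\nabla\chi_t\cdot\nabla Q_k+(\Delta\chi_t)Q_k\big).
\]
Set $\vec\cR:=(-\partial_tQ,\dot\cR)$. By \eqref{Qpoint}, $\|\vec\cR\|\lesssim t^{-11/2}$ and $\|\nabla\vec\cR\|\lesssim t^{-5}$. Let $\vec\psi$ be the solution of $\partial_t\vec\psi=(\dot\psi,\Delta\psi)+\vec\cR$ given by the Duhamel integral from $S$. The energy inequality gives
\[
\|\vec\psi\|\lesssim t^{-\frac92},\qquad \|\nabla\vec\psi\|\lesssim t^{-4}.
\]
Hence $\|\psi\|_{L^{14/3}}\lesssim\|\psi\|_{\dot H^1}^{4/7}\|\psi\|_{\dot H^2}^{3/7}\lesssim t^{-30/7}$. Since $t^3U$ is bounded in $L^{10/7}+L^2$, we also have $\|\dot\psi\|_*\lesssim t^{-1}\|\dot\psi\|_{H^1}\lesssim t^{-5}$. Thus $\vec\phi:=(Q,0)+\vec\psi$ satisfies
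\begin{equation}\label{phi}
\|\vec\phi\|\lesssim t^{-\frac92},\qquad t^{-\frac67}\|\phi\|_{L^{14/3}}+\|\phi\|_{X(I_t)}+\|\dot\phi\|_*\lesssim t^{-5}.
\end{equation}

\textbf{Step 2: The rest of the remainder.}
Let $\vec h:=\vec g-\vec\phi$. By \eqref{geq}, it solves \eqref{lin} with $\hat m=m$, $\hat n=n$ and
\begin{gather*}
P=\int_0^1f'(U+\theta g)\dd\theta-V,\\
\vec F=\Big(0,\ \Psi_0+\chi_t\sum_k(V-V_k)Q_k+V\psi+P\phi\Big).
\end{gather*}
The bound for $P$ follows from \eqref{gStr} and \eqref{Pbound}. The first three terms of $\vec F$ are $O(t^{-6})$ in $L^2$, by Lemma \ref{lem:Psi}, \eqref{Qpoint} and \eqref{local} respectively. The last one is $O(t^{-8})$ in $L^1(I_t;L^2)$. Together with \eqref{local} and \eqref{phi}, this shows that
\[
|\omega(\vec h)|+t^3\int_{I_t}\|\vec F\|\lesssim t^{-5},\qquad |a^-(\vec h(T))|\lesssim T^{-5}.
\]

If $S<\infty$, Proposition \ref{prop:linear} with $w=t^{-5}$ gives $\|\vec h\|\lesssim t^{-5}$. If $S=\infty$, we apply it on $[T,S']$ with $w=t^{-5}+\eta t^{-3}$, where $\eta>0$. The condition at $S'$ holds for large $S'$, because $\|\vec h\|=o(t^{-3})$. Letting $S'\to\infty$ and then $\eta\to0$ gives the same bound.

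By Hardy's inequality, $\|Vh\|_{L^2}\lesssim t^2\|\vec h\|$. Therefore $\|\vec g\|\lesssim t^{-9/2}$ and $t^{-2}\|Vg\|_{L^2}+\|\dot g\|_*\lesssim t^{-5}$. The bounds for $m$ and $n$ follow from \eqref{mn}.
\end{proof}

\section{The ODE system for the parameters}\label{sec:ode}

\subsection{Orbits of the reduced system}
If $c\in\Eq(z)$, the symmetric matrix $\nabla^2\Phi_z(c)$ has positive entries. By homogeneity, $\nabla^2\Phi_z(c)c=2\nabla\Phi_z(c)=12c$. The Perron--Frobenius theorem gives
\begin{equation}\label{PF}
|\nabla^2\Phi_z(c)|=12\qquad(c\in\Eq(z)).
\end{equation}

\begin{lemma}\label{lem:orbits}
If $(z,\ell)\in\cP$, then $\ell_k\asymp t^{-2}$ and $-\ell_k'\asymp t^{-3}$ for large $t$, and $t^2\ell(t)$ converges to a point of $\Eq(z)$.
\end{lemma}

\begin{proof}
Each $\ell_k$ is strictly convex and tends to $0$. Hence $\ell_k'<0$ and $\ell'\to0$, and conservation of energy gives $|\ell'|^2=2\Phi_z(\ell)\lesssim|\ell|^3$.

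Fix $t$, and let $M:=\ell_j(t)$ be the largest component. Then $\ell_j\geq M/2$ on $[t,t_1]$, where $t_1:=t+c_0M^{-1/2}$. For $k\neq j$, the function $y:=\ell_k-\ell_k(t_1)$ satisfies $y''\gtrsim M^{3/2}y^{1/2}$ on this interval. Multiplying by $-y'$ and integrating up to $t_1$, we get $-y'\gtrsim M^{3/4}y^{3/4}$. Hence $\ell_k(t)\geq y(t)\gtrsim M^3(t_1-t)^4\gtrsim M$. So the components are comparable, and $-(\sum\ell_k)'\asymp(\sum\ell_k)^{3/2}$. This gives $\ell_k\asymp t^{-2}$. Integrating \eqref{ODE} then gives $-\ell_k'\asymp t^{-3}$.

For the convergence we use the argument of Haraux and Jendoubi \cite{HJ}. As a function of $s=\log t$, the vector $\gamma:=t^2\ell$ solves
\begin{equation}\label{auto}
\gamma_{ss}=5\gamma_s-\nabla\mathcal K(\gamma),\qquad \mathcal K(\gamma):=3|\gamma|^2-\Phi_z(\gamma).
\end{equation}
It stays in a compact subset of $(0,\infty)^K$, and $\gamma_s$ is bounded. For small $\eta>0$, the function $\mathcal H:=\frac12|\gamma_s|^2+\mathcal K-\eta\gamma_s\cdot\nabla\mathcal K$ satisfies $\mathcal H_s\gtrsim|\gamma_s|^2+|\nabla\mathcal K|^2$. Thus $\mathcal H$ increases to a limit $\mathcal H_\infty$, while $\gamma_s\to0$, $\nabla\mathcal K(\gamma)\to0$ and $\mathcal K(\gamma)\to\mathcal H_\infty$.

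We apply the \L ojasiewicz gradient inequality to the analytic function $\mathcal K$ near the compact limit set of $\gamma$. It gives $(\mathcal H_\infty-\mathcal H)^\theta\lesssim|\gamma_s|+|\nabla\mathcal K|$ for large $s$, with some $\theta\in[\frac12,1)$. Unless $\gamma$ is eventually constant, it follows that $|\gamma_s|\lesssim-\partial_s(\mathcal H_\infty-\mathcal H)^{1-\theta}$. So $\gamma$ converges to a critical point of $\mathcal K$.
\end{proof}

For $(z,\ell)\in\cP$, put $p_0:=(\ell_k,z_k)_k$ and $v_0:=p_0'$, so that $v_0'=\cA(p_0)$. We call a set $\cB\subset\cP$ \emph{uniform} if there are $C_0$ and $t_0$ such that, for all $(z,\ell)\in\cB$ and $t\geq t_0$, the pair $(p_0,v_0)$ satisfies \eqref{regular} with constant $C_0/2$, and
\[
-\ell_k'\geq C_0^{-1}t^{-3},\qquad |\nabla^2\Phi_z(\ell)|\leq13t^{-2}.
\]
By Lemma \ref{lem:orbits} and \eqref{PF}, each single point of $\cP$ is uniform. All constants and time thresholds below are uniform over such a set.

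\begin{definition}
A solution \emph{follows} $(z,\ell)$ on an interval if it has there a decomposition \eqref{decomp} with
\begin{equation}\label{tube}
|p-p_0|+t|v-v_0|\leq t^{-\frac72},\qquad \|\vec g\|\leq t^{-4}.
\end{equation}
We denote by $\cM_T(z,\ell)$ the set of solutions which follow $(z,\ell)$ on $[T,\infty)$ and satisfy $a^-(T)\in B_T$.
\end{definition}

For large times this decomposition is unique by Lemma \ref{lem:mod}, and the solution is admissible. By \eqref{trans}, the sets $\cM_T(z,\ell)$ increase with $T$. Their elements satisfy \eqref{refined}, by Proposition \ref{prop:refined}. Since $\partial_{x_k}\cA=O(t^{-4})$, we also have
\begin{equation}\label{DA}
|\partial_p\cA(p)|\leq\tfrac{27}2t^{-2}\qquad\text{if }|p-p_0(t)|\leq t^{-\frac72}.
\end{equation}

\subsection{The orbit attached to a solution}

\begin{lemma}\label{lem:ode}
Let $\sigma\in\{\frac{13}4,4\}$. Suppose that on $[T,S]$
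\[
|\xi'-\eta|\leq Bt^{-\sigma-1},\qquad |\eta'|\leq\tfrac{27}2t^{-2}|\xi|+Bt^{-\sigma-2},
\]
and that $|\xi(S)|+S|\eta(S)|\leq BS^{-\sigma}$. Then $|\xi|+t|\eta|\lesssim Bt^{-\sigma}$.
\end{lemma}

\begin{proof}
Let $N:=\sup t^\sigma|\xi|$. Two integrations from $S$ give $N\leq\frac{27}{2\sigma(\sigma+1)}N+CB$. Since $\sigma(\sigma+1)\geq\frac{221}{16}>\frac{27}2$, we get $N\lesssim B$. One integration then bounds $\eta$.
\end{proof}

\begin{proposition}\label{prop:orbit}
Let $u\in\cM$ have centers $z$. There is a unique $(z,\ell)\in\cP$ satisfying \eqref{shadow}, and $u\in\cM_T(z,\ell)$ for all large $T$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:mod} at the parameters of Theorem \ref{thm:JZZ}, with $\tilde v^{\lambda_k}=-\tilde b_k$ and $\tilde v^{x_k}=0$. We find that $u$ is admissible for large $t$, with some $C_0$, and that
\[
\|\vec g\|=o(t^{-3}),\qquad x_k\to z_k,\qquad \operatorname{dist}(t^2\lambda,\Eq(z))\to0 .
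\]
By \eqref{trans}, $|a^-|<t^{-5}$ for all large $t$. So Proposition \ref{prop:refined} applies.

Integrating $(v^{x_k})'=O(t^{-6})$ and $x_k'=v^{x_k}+O(t^{-5})$ from infinity gives $|x_k-z_k|+t|v^{x_k}|\lesssim t^{-4}$. Hence $\tilde n:=(v^\lambda)'-\nabla\Phi_z(\lambda)=O(t^{-6})$. Consider the equation
\[
\xi(t)=\int_t^\infty m^\lambda\dd\tau+\int_t^\infty(\tau-t)\big(\nabla\Phi_z(\lambda+\xi)-\nabla\Phi_z(\lambda)-\tilde n\big)\dd\tau .
\]
By \eqref{PF}, $|\nabla^2\Phi_z(\lambda+\xi)|\leq13t^{-2}$ when $\xi=O(t^{-4})$ and $t$ is large. Also $\int_t^\infty(\tau-t)\tau^{-6}\dd\tau=t^{-4}/20$. So for large $T$, the right side is a contraction of ratio $13/20$ on a fixed large ball for the norm $\sup_{t\geq T}t^4|\xi|$.

For the fixed point, $\ell:=\lambda+\xi$ solves \eqref{ODE}, and $|\ell-\lambda|+t|\ell'-v^\lambda|\lesssim t^{-4}$. This proves \eqref{shadow}, and shows that $u\in\cM_T(z,\ell)$ for large $T$.

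Suppose that $\bar\ell$ also satisfies \eqref{shadow}. Bubbles with different centers have $\dot H^1$ product $O(t^{-6})$. Hence
\[
t^4|\ell-\bar\ell|^2\lesssim\sum_k\|W_{\ell_k,z_k}-W_{\bar\ell_k,z_k}\|_{\dot H^1}^2\lesssim t^{-4}.
\]
Thus $N:=\sup_{t\geq T}t^4|\ell-\bar\ell|$ is finite. Integrating \eqref{ODE} twice gives $N\leq\frac{13}{20}N$ for large $T$. So $\ell=\bar\ell$.
\end{proof}

\section{The difference of two solutions}\label{sec:diff}

Let $u$ and $\bar u$ be two solutions. Quantities attached to $\bar u$ carry a bar, and $[Y]:=Y-\bar Y$ denotes the difference. We set
\[
\vec h:=[\vec g],\qquad \delta:=t^2|[p]|+t^3|[v]| .
\]

\begin{proposition}\label{prop:diff}
Suppose that $u$ and $\bar u$ follow the same $(z,\ell)$ on $[T,S]$, with $S<\infty$, and satisfy \eqref{refined} there. Let $B:=T^3|[a^-](T)|+S^{-1/4}$. Then, on $[T,S]$,
\begin{gather}
t^3\|\vec h(t)\|+t^{\frac54}\delta(t)\lesssim B,\label{diff1}\\
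T^3|[a^-](t)|\lesssim\big(e^{-c_0(t^3-T^3)}+T^{-2}\big)B.\label{diff2}
\end{gather}
\end{proposition}

\begin{proof}
Let $N_1:=\sup t^3\|\vec h\|$ and $N_2:=\sup t^{5/4}\delta$, the suprema being over $[T,S]$. By \eqref{tube}, $\delta\leq2t^{-3/2}$ and
\begin{equation}\label{terminal}
S^3\|\vec h(S)\|+S^{\frac54}\delta(S)\lesssim B .
\end{equation}
Each $W_k$ changes by at most a bounded factor along the segment from $p$ to $\bar p$. So for a function $Y$ of the parameters, each of our bounds on $\DD Y$, multiplied by $\delta$, is a bound on $[Y]$.

\textbf{Step 1: The remainders.}
We subtract the two equations \eqref{geq}. Then $\vec h$ solves \eqref{lin} along the parameters of $u$, with $\hat m=[m]$, $\hat n=[n]$ and
\begin{gather*}
P=\int_0^1f'(U+\bar g+\theta h)\dd\theta-V,\\
\vec F=(0,[\Psi]+F_*)-\bar m^\alpha[\ep_\alpha]-\bar n^\alpha[\ev_\alpha],\\
F_*:=\big(f(U+\bar g)-f(U)\big)-\big(f(\bar U+\bar g)-f(\bar U)\big).
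\end{gather*}
The bound for $P$ follows from \eqref{gStr} and \eqref{Pbound}. By Lemma \ref{lem:Psi} and \eqref{refined},
\[
\|[\Psi]\|_{L^2}+\|\bar m^\alpha[\ep_\alpha]\|+\|\bar n^\alpha[\ev_\alpha]\|\lesssim(t^{-4}+t^{-3}+t^{-6})\delta .
\]
By \eqref{nonlin}, $|F_*|\lesssim\delta\big(\bar V|\bar g|+\bar U|\bar g|^{4/3}\big)$. The local bound in \eqref{refined} gives $\|\bar V\bar g\|_{L^2}\lesssim t^{-3}$. By \eqref{gStr}, $\bar U|\bar g|^{4/3}$ is $O(t^{-6})$ in $L^1(I_t;L^2)$. Therefore
\[
t^3\int_{I_t}\|\vec F\|\lesssim t^{-2}\sup_{I_t}\delta\leq T^{-\frac14}N_2\,t^{-3}.
\]
Since $\omega(\vec g)=0$ and $\bar\omega(\vec{\bar g})=0$, we also have
\begin{equation}\label{almost}
|\omega(\vec h)|+|a^-(\vec h)-[a^-]|\lesssim\delta\|\vec{\bar g}\|\lesssim t^{-\frac92}\delta .
\end{equation}
Proposition \ref{prop:linear}, with $w=t^{-3}$, now yields
\begin{equation}\label{N1}
N_1\lesssim B+T^{-\frac14}N_2 .
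\end{equation}

\textbf{Step 2: The modulation equations.}
Put
\[
\err:=t^{-\frac32}\|\vec h\|+t^{-\frac92}\delta\ \leq\ T^{-\frac14}(N_1+N_2)\,t^{-\frac{17}4}.
\]
Subtracting the two equations \eqref{meq} gives
\begin{equation}\label{dm}
|[m]|\lesssim\|\vec h\|+t^{-\frac92}\delta\lesssim t^{\frac32}\err .
\end{equation}
Regard $E_\alpha$ in \eqref{Ealpha} as a function of $(p,v,\vec g,m)$ in the region $\|\vec g\|\lesssim t^{-9/2}$, $|m|\lesssim t^{-5}$. By Lemma \ref{lem:Psi}, \eqref{cross}, \eqref{nonlin} and \eqref{Gram}, we have $\DD E_\alpha=O(t^{-6})$, and the derivatives of $E_\alpha$ in $\vec g\in\cE$ and in $m$ are $O(t^{-5/2})$. Hence $|[E_\alpha]|\lesssim\err/t$. Also $\DD(v^\beta\la\dot g,U_{\alpha\beta}\ra)=O(t^{-11/2})$. So \eqref{neq} and \eqref{Gram} give
\begin{equation}\label{dn}
(G_0[n])_\alpha=v^\beta\la\dot h,U_{\alpha\beta}\ra+O(\err/t).
\end{equation}

\textbf{Step 3: Corrected parameters.}
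We show that $[m]$ and $t[n]$ are $O(\err)$ once small time derivatives are removed from $[m]$ and $[n]$. Let $\Theta(t,x)$ satisfy $|\Theta|+t|\partial_t\Theta|\lesssim t^2U$. By \eqref{norms},
\[
\|\chi_t\Theta\|_{L^{10/7}}+t\|\partial_t(\chi_t\Theta)\|_{L^{10/7}}\lesssim t^{-\frac12},\qquad \|(1-\chi_t)\Theta\|_{L^2}\lesssim t^{-\frac32}.
\]
We have $\partial_th=\dot h-[m]^\beta U_\beta-\bar m^\beta[U_\beta]$, and the last term is $O(t^{-5}\delta)$ in $L^2$. Using \eqref{dm}, we deduce that
\begin{equation}\label{normalform}
|\la h,\chi_t\Theta\ra|\lesssim t\err,\qquad \frac{\mathrm d}{\mathrm dt}\la h,\chi_t\Theta\ra=\la\dot h-[m]^\beta U_\beta,\Theta\ra+O(\err).
\end{equation}
Define
\[
r_\alpha:=\la h,\chi_tU_\alpha\ra,\qquad s_\alpha:=\la h,\chi_tv^\beta U_{\alpha\beta}\ra .
\]
We apply \eqref{normalform} with $\Theta=U_\alpha$ and with $\Theta=tv^\beta U_{\alpha\beta}$. In the first case $\la\dot h,U_\alpha\ra=O(\err)$, by \eqref{almost}. In the second case $\la U_\gamma,\Theta\ra=O(t^{-2})$, by \eqref{Gram}. With \eqref{dm} and \eqref{dn} we obtain
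\[
|r|+t|s|\lesssim t\err,\qquad r'=-G_0[m]+O(\err),\qquad s'=G_0[n]+O(\err/t).
\]
Now set $\xi:=[p]+G_0^{-1}r$ and $\eta:=[v]-G_0^{-1}s$. Recall that $[p]'=[v]+[m]$ and $[v]'=[\cA]+[n]$. By \eqref{DA},
\[
|\xi'-\eta|\lesssim\err,\qquad |\eta'|\leq\tfrac{27}2t^{-2}|\xi|+C\err/t .
\]
Lemma \ref{lem:ode} with $\sigma=13/4$, together with \eqref{terminal}, gives
\begin{equation}\label{N2}
N_2\lesssim B+T^{-\frac14}(N_1+N_2).
\end{equation}

For large $T$, \eqref{N1} and \eqref{N2} imply \eqref{diff1}. The hypotheses of Proposition \ref{prop:linear} in Step 1 then hold with constant $CB$. The second bound in \eqref{linconcl}, combined with \eqref{almost}, gives \eqref{diff2}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Existence, uniqueness and continuous dependence}

\begin{proposition}\label{prop:exist}
Let $\cB\subset\cP$ be uniform, and let $T$ be large in terms of $\cB$. For every $(z,\ell)\in\cB$ and $A\in B_T$ there is exactly one $u\in\cM_T(z,\ell)$ with $a^-(T)=A$. It satisfies
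\begin{equation}\label{close}
|p-p_0|+t|v-v_0|\lesssim t^{-4}.
\end{equation}
For each $t\geq T$, both $\vec u(t)$ and $a^-(t)$ depend continuously on $(z,\ell(T),\ell'(T),A)$.
\end{proposition}

\begin{proof}
Uniqueness follows by letting $S\to\infty$ in \eqref{diff1}.

\textbf{Step 1: Final data.}
Let $S>T$. In this step all objects are taken at time $S$ and at the parameters $(p_0(S),v_0(S))$. For $y\in\RR^K$ put
\[
\vec g_S(y):=\Pi\Big((Q,0)+\frac12\sum_ky_k\big(\nu^{-1}\lambda_k\cY_k,-\cY_k\big)\Big).
\]
By \eqref{proj}, \eqref{Qnorm} and \eqref{local}, the affine map $y\mapsto a^-(\vec g_S(y))$ has linear part $\mathrm{Id}+O(S^{-2})$ and constant term $O(S^{-5})$. So for each $\zeta$ in the closed unit ball of $\RR^K$ there is a unique $y=O(S^{-5})$ with $a^-(\vec g_S(y))=S^{-5}\zeta$. Let $u^\zeta$ be the solution with data $\vec U(p_0,v_0)+\vec g_S(y)$ at time $S$. Note that $\|\vec g_S(y)-(Q,0)\|\lesssim S^{-5}$.

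\textbf{Step 2: Choice of the stable components.}
Let $T_\zeta\in[T,S]$ be the infimum of the times $\tau\geq T$ such that, on $[\tau,S]$, the solution $u^\zeta$ exists, follows $(z,\ell)$, and satisfies $|a^-|\leq t^{-5}$. By \eqref{gStr} its Strichartz norm on $(T_\zeta,S]$ is finite. So the solution and its decomposition extend slightly beyond $T_\zeta$.

Proposition \ref{prop:refined} gives \eqref{refined} on $[T_\zeta,S]$. We apply Lemma \ref{lem:ode} with $\sigma=4$ to $\xi=p-p_0$ and $\eta=v-v_0$, using \eqref{DA}. This gives \eqref{close} on $[T_\zeta,S]$. Thus both inequalities in \eqref{tube} are strict there. Consequently, either $T_\zeta=T$ or $|a^-(T_\zeta)|=T_\zeta^{-5}$.

By \eqref{trans}, whenever $t^5|a^-|=1$, this quantity exceeds $1$ at all slightly earlier times. It follows that $t^5|a^-|<1$ on $(T_\zeta,S]$, and that $T_\zeta=S$ if $|\zeta|=1$. With the continuity of the flow, it also follows that $T_\zeta$ is continuous in $\zeta$. Therefore
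\[
\zeta\mapsto T_\zeta^5\,a^-(T_\zeta)
\]
is a continuous map of the closed unit ball to itself, equal to the identity on the boundary. By Brouwer's theorem it is onto. Choose $\zeta$ with image $T^5A$. Since $|T^5A|<1$, we must have $T_\zeta=T$.

We have found a solution $u_S$ which follows $(z,\ell)$ on $[T,S]$, satisfies \eqref{refined} and \eqref{close}, and has $a^-(T)=A$.

\textbf{Step 3: The limit $S\to\infty$.}
For $S'>S$, apply Proposition \ref{prop:diff} to $u_S$ and $u_{S'}$ on $[T,S]$. Here $B=S^{-1/4}$. So $\vec u_S$ and its parameters converge, locally uniformly on $[T,\infty)$. By \eqref{gStr} the local Strichartz norms are bounded. The limit is therefore a solution of \eqref{NLW}. It lies in $\cM_T(z,\ell)$, and it satisfies \eqref{close} and $a^-(T)=A$.

\textbf{Step 4: Continuity.}
Let $(z_i,\ell_i,A_i)\to(z,\ell,A)$ in the stated sense, and let $u_i$ and $u$ be the corresponding solutions. Fix $S$. Then $\ell_i\to\ell$ in $C^1([T,S])$. By \eqref{close}, $u_i$ follows $(z,\ell)$ on $[T,S]$ for large $i$. So Proposition \ref{prop:diff} applies to $u_i$ and $u$, with $B=T^3|A_i-A|+S^{-1/4}$. Let $i\to\infty$ and then $S\to\infty$.
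\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Part (1) is Proposition \ref{prop:orbit}.

For (2), let $u_{T,A}$ be the solution given by Proposition \ref{prop:exist}. Then $\{u_{T,A}:A\in B_T\}=\cM_T(z,\ell)$, and these sets increase with $T$. They lie in $\cM(z,\ell)$ by \eqref{close}, and they cover it by Proposition \ref{prop:orbit}. For two elements of $\cM_T(z,\ell)$, apply \eqref{diff1} on $[t,S]$ and let $S\to\infty$. This gives
\begin{equation}\label{Lip}
\|[\vec u](t)\|\lesssim\delta(t)+\|\vec h(t)\|\lesssim t^{\frac74}|[a^-](t)|\qquad(t\geq T).
\end{equation}
Conversely, $a^-(T)$ is a Lipschitz function of $\vec u(T)$, by Lemma \ref{lem:mod}. This proves (2).

For (3), both solutions lie in some $\cM_T(z,\ell)$. Applying \eqref{diff2} on $[\tau,S]$ and letting $S\to\infty$, we get
\[
|[a^-](t)|\leq C\big(e^{-c_0(t^3-\tau^3)}+\tau^{-2}\big)|[a^-](\tau)|\qquad(T\leq\tau\leq t).
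\]
So for large times $|[a^-]|$ is at least halved whenever $t^3$ increases by a fixed large constant. It therefore decays exponentially in $t^3$, and \eqref{Lip} proves (3). \qed

\begin{proof}[Proof of Corollary \ref{cor:sym}]
Let $u\in\cM_T(z,\ell)$, and let $O$ be an isometry fixing each $z_k$. Conditions \eqref{decomp} and \eqref{tube} are preserved when $O$ acts on the solution and on its parameters. Since $\cY$ is radial, $a^-$ is unchanged. Thus $u(t,Ox)$ lies in $\cM_T(z,\ell)$ and has the same value of $a^-(T)$. By Proposition \ref{prop:exist}, it equals $u$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:manifold}}
\textbf{Step 1: The reduced orbits.}
Let $c\in\Eq(z)$ be nondegenerate of index $d$. The linearization of \eqref{auto} at $(c,0)$ has as eigenvalues the roots $\mu$ of
\[
\mu^2-5\mu+6-h=0,\qquad h\in\operatorname{spec}\nabla^2\Phi_z(c).
\]
If $h>6$, one root is negative and the other is positive. If $h<6$, both have positive real part. So the equilibrium is hyperbolic, with a stable manifold of dimension $d$. The equilibrium and its local stable manifold persist and depend smoothly on $z$.

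An element of $\cP^d$ lies on such a local stable manifold for all large $s$. We take as coordinates $z$ and the position of $(\gamma,\gamma_s)$ on it at a fixed large time. In this way $\cP^d$ is a manifold of dimension $5K+d$. Orbits on a small local stable manifold stay close to the equilibrium. Hence, by \eqref{PF}, $\cP^d$ is covered by countably many open uniform sets.

\textbf{Step 2: Charts for $\cM^d$.}
For an open uniform set $\cB\subset\cP^d$ and large $T$, Proposition \ref{prop:exist} gives an injective map
\[
\Xi_{\cB,T}:\cB\times B_T\to\cM^d .
\]
Countably many of the images cover $\cM^d$. For $T'\geq T$, the map $\Xi_{\cB,T'}^{-1}\circ\Xi_{\cB,T}$ sends $(z,\ell,A)$ to $(z,\ell,a^-(T'))$. It is continuous and injective. By invariance of domain, it is a homeomorphism onto an open set.

Two charts $\Xi_{\cB_1,T_1}$ and $\Xi_{\cB_2,T_2}$ overlap only above $\cB_1\cap\cB_2$. There, both embed as open sets in $\Xi_{\cB_1\cap\cB_2,T'}$ for $T'\geq\max(T_1,T_2)$. So the charts are compatible. In each chart, $z$ and $\vec u(t)$ are continuous for large $t$. They separate points, so the topology is Hausdorff. Thus $\cM^d$ is a manifold of dimension $(5K+d)+K$.

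On a small compact neighborhood of a point, the solution determines the ordering of its centers. There $u\mapsto\vec u(t)$ is continuous and injective, hence an embedding. This proves (1).

\textbf{Step 3: The remaining assertions.}
Parts (2) and (4) follow from Propositions \ref{prop:generic} and \ref{prop:index} below, and from Theorem \ref{thm:main} applied to $\ell=ct^{-2}$. For $K\leq3$, Proposition \ref{prop:small} shows that there is one equilibrium, nondegenerate of index $1$. Its stable manifold consists of the equilibrium and two orbits. These are given by $\gamma=c(z)(1-t_0e^{-s})^{-2}$, $t_0\in\RR$. This proves (3). \qed

\begin{remark}
Step 2 applies also to a single $(z,\ell)\in\cP$, degenerate or not. It shows that $\cM(z,\ell)$ is an increasing union of open $K$-cells. By Brown's theorem \cite{Bro}, it is homeomorphic to $\RR^K$.
\end{remark}

\appendix

\section{Analysis of the algebraic equations}\label{app}

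Let $M=M(z)$ be the symmetric matrix with zero diagonal and entries $M_{jk}=\frac\kappa6|z_j-z_k|^{-3}$ for $j\neq k$. With $y_k=\sqrt{c_k}$, the points of $\Eq(z)$ are the positive solutions of
\begin{equation}\label{alg}
y_k=\sum_jM_{kj}y_j^3\qquad(1\leq k\leq K).
\end{equation}
At such a point
\begin{equation}\label{Hess}
\nabla^2\Phi_z(c)=3\,\mathrm{Id}+9\,(M_{jk}y_jy_k)_{j,k}.
\end{equation}
The Jacobian matrix $\mathrm{Id}-3M\operatorname{diag}(y_k^2)$ of \eqref{alg} is conjugate to $\frac13(6-\nabla^2\Phi_z(c))$. So $c$ is nondegenerate exactly when the Jacobian determinant $J(y)$ is nonzero.

\begin{proposition}\label{prop:small}
If $K\in\{2,3\}$, then $\Eq(z)$ is a single point, nondegenerate of index $1$.
\end{proposition}

\begin{proof}
The eigenvalue count is that of \cite[Proposition A.1]{JZZ}. The second matrix in \eqref{Hess} has trace zero and the eigenvalue $9$. For $K=3$ its determinant is positive. In both cases its other eigenvalues are negative. So every equilibrium is nondegenerate of index $1$.

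Let $\Sigma$ be the part of the unit sphere in $(0,\infty)^K$. The map $c\mapsto c/|c|$ identifies $\Eq(z)$ with the set of critical points of $\Phi_z|_\Sigma$. The Hessian there is the restriction of $(\nabla^2\Phi_z(c)-6)/|c|$ to $c^\perp$. Thus all critical points are nondegenerate local maxima.

The gradient flow on $\Sigma$ is $\theta_k'=\partial_k\Phi_z(\theta)-3\Phi_z(\theta)\theta_k$. For small $\theta_k$ the right side is at least $c_0\theta_k^{1/2}-C\theta_k>0$. So each forward orbit stays in a compact set and converges to a critical point. The basins of attraction are open and disjoint, and they cover the connected set $\Sigma$. Hence there is exactly one.
\end{proof}

For the next two proofs, divide the $K$ points into pairs if $K$ is even, and into pairs and one equilateral triangle if $K$ is odd. Choose the size of each group so that $M_{jk}=1$ within it. Place the groups at mutual distances comparable to a large number $R$. As $R\to\infty$, $M(z)$ tends to an invertible block diagonal matrix $M^\infty$.

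\begin{proposition}\label{prop:generic}
There is a real analytic function on $\mathcal C$, not identically zero, such that off its zero set $\Eq(z)$ is finite and consists of nondegenerate points.
\end{proposition}

\begin{proof}
For an invertible matrix $M$, the system \eqref{alg} reads $y_k^3=(M^{-1}y)_k$. The leading monomials $y_k^3$ are pairwise coprime. So the quotient of $\mathbb C[y]$ by these equations has as a basis the $3^K$ monomials of degree at most $2$ in each variable. Hence there are $3^K$ complex solutions, counted with multiplicity.

The eigenvalues of multiplication by $J$ on the quotient are the values of $J$ at the solutions \cite[Chapters 2 and 4]{CLO}. The determinant of this operator is a polynomial in the entries of $M$ and $M^{-1}$. Multiplying it by a large power of $\det M$, we obtain a polynomial $\mathcal D(M)$. It is nonzero exactly when $M$ is invertible and \eqref{alg} has $3^K$ distinct complex solutions, and then $J\neq0$ at each of them.

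We claim that $\mathcal D(M^\infty)\neq0$. For a pair, the equations $y_1=y_2^3$ and $y_2=y_1^3$ reduce to $y_1^9=y_1$, and have $9$ distinct solutions. For the triangle, the equations $y_k=\sum_{j\neq k}y_j^3$ have the following $27$ distinct solutions:
\begin{itemize}
\item the $3$ vectors $(y,y,y)$ with $y=2y^3$;
\item the $6$ permutations of $(0,i,-i)$;
\item the $18$ permutations of vectors $(y,y,2y^3)$ with $4y^6+2y^4+y^2+1=0$.
\end{itemize}
For the last family, note that $8w^4+w-1=(2w-1)(4w^3+2w^2+w+1)$. The cubic factor has positive derivative on $\RR$, so it has three distinct complex roots, and none of them is $0$ or $\frac12$. This proves the claim.

It follows that $\mathcal D(M(z))\neq0$ for the above configurations with $R$ large. The function $z\mapsto\mathcal D(M(z))$ is real analytic on the connected set $\mathcal C$. So its zero set is closed and has measure zero.
\end{proof}

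\begin{proposition}\label{prop:index}
For the above configurations with $R$ large, $\Eq(z)$ contains a nondegenerate point of index $d$ for each $1\leq d\leq K/2$.
\end{proposition}

\begin{proof}
There are $\lfloor K/2\rfloor$ groups. Select $d$ of them. Let $y_k^\infty=1$ on the selected pairs, $y_k^\infty=2^{-1/2}$ on the triangle if it is selected, and $y_k^\infty=0$ otherwise. This solves \eqref{alg} for $M^\infty$.

The right side of \eqref{Hess} then has the eigenvalue $12$ with multiplicity $d$. Its other eigenvalues belong to $\{-6,-\frac32,3\}$, and $J(y^\infty)\neq0$. For large $R$, the implicit function theorem gives a real solution $y=y^\infty+O(R^{-3})$ of \eqref{alg}.

Let $k$ be outside the selected groups. In the equation for $y_k$, the selected groups contribute at least $c_0R^{-3}$, and the others contribute $O(R^{-9})$. Hence $y$ is positive. By \eqref{Hess}, the corresponding point of $\Eq(z)$ is nondegenerate of index $d$.
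\end{proof}

\end{document}
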